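\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

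\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{Slopes and non-vanishing of triple product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be any positive integer, $p\nmid N$ an odd prime and $\chi$ a Dirichlet character of conductor $p^n$ with $n\geq 10$. Consider the twists by $\chi^{-1}$ of the newforms of level dividing $Np^n$ and character $\chi^2$. We prove that, among the triples of such forms with balanced weights and root number $+1$, ordered by weight, $100\%$ have a nonzero central triple product $L$-value. The proof combines $p$-adic families in which the slope is an analytic variable with a non-vanishing theorem for trilinear periods on arbitrary product sets of positive density.
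\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\pi_0,\pi_1,\pi_2$ be cuspidal automorphic representations of $\PGL_2(\A)$ generated by holomorphic newforms. The subject of this paper is the central value $L(\frac12,\pi_0\times\pi_1\times\pi_2)$ of their triple product $L$-function, which has degree $8$. We ask how often it vanishes when the level is fixed and the three weights vary.

Write $2m(\pi)+2$ for the weight of $\pi$. The triple is called \emph{balanced} if each $m(\pi_i)$ is at most the sum of the other two. When the root number is $-1$ the central value is zero. When it is $+1$, the conjectures of Katz and Sarnak (\cite{KS}) predict that the central value is nonzero outside a set of triples of density zero.

For the $L$-function of a single newform, mollified moments give non-vanishing for half of the forms with root number $+1$ (Iwaniec and Sarnak, \cite{IS2}). Proportion one was recently obtained for forms of level one and their quadratic twists, by means of congruences modulo $2$ (see Xue, \cite{Xu}). Much less is known for triple products. The exact averages of Feigon and Whitehouse (\cite{FW}) and of Guan (\cite{Gu}) produce many nonzero values in the level aspect, but not a positive proportion. The $p$-adic $L$-functions of Hsieh (\cite{Hs}) and of Greenberg and Seveso (\cite{GS}) interpolate the balanced values along families of bounded slope. These families contain a set of forms of density zero, and to use them one must also know that the $p$-adic $L$-function is not identically zero.

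We prove the prediction for every tame level, provided that the forms are sufficiently ramified principal series at one prime. We fix:
\begin{enumerate}
\item[(i)] a positive integer $N$ and an odd prime $p\nmid N$;
\item[(ii)] a character $\chi$ of $\Z_p^\times$ of conductor $p^n$, where $n\geq 10$.
\end{enumerate}
Let $\cF(M)$ be the set of $\pi$ as above such that $1\leq m(\pi)\leq M$, the prime-to-$p$ conductor of $\pi$ divides $N$, and $\pi_p$ is induced from a character of $\Q_p^\times$ extending $\chi$. These are the twists by $\chi^{-1}$ of the newforms of level dividing $Np^n$, character $\chi^2$ and weight between $4$ and $2M+2$. We have $|\cF(M)|\asymp M^2$.

\begin{theo}[Cor.~\ref{main}]\label{intro1}
The number of balanced triples $(\pi_0,\pi_1,\pi_2)\in\cF(M)^3$ such that
$$\varepsilon(\tfrac12,\pi_0\times\pi_1\times\pi_2)=+1\quad\text{and}\quad L(\tfrac12,\pi_0\times\pi_1\times\pi_2)=0$$
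is $o(M^6)$ as $M\to\infty$.
\end{theo}

If $N=1$ all balanced triples have root number $-1$. If $N>1$ there are $\asymp M^6$ balanced triples with root number $+1$, as one sees by taking the $\pi_i$ to be Steinberg at one prime dividing $N$ and unramified at the others. Theorem \ref{intro1} then says that $100\%$ of them have a nonzero central value. We obtain no rate of convergence. The number $10$ in (ii) has not been optimized, but the method needs a wildly ramified prime and does not treat squarefree levels.

By the work of Prasad, and of Harris and Kudla, Theorem \ref{intro1} is a statement on the trilinear period $\cP$ of automorphic representations of $G=B^\times/\mathbb{G}_m$, where $B$ is a definite quaternion algebra. Call a set of triples of bounded level \emph{thick} if the number of its elements with all $m(\pi_i)\leq M$ is not $o(M^6)$. Call a triple \emph{locally distinguished} if it has a nonzero invariant trilinear form at every place. We prove two results of different natures. The first one is $p$-adic.

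\begin{theo}[Th.~\ref{structure}]\label{intro2}
Let $Z$ be a thick set of balanced triples on which $\cP$ vanishes, all components at $p$ being induced from characters extending $\chi$. Then there are sets $A_0,A_1,A_2$ such that $\cP$ vanishes on every triple in $A_0\times A_1\times A_2$ and $Z\cap(A_0\times A_1\times A_2)$ is thick.
\end{theo}

The second one is archimedean and involves no condition at $p$.

\begin{theo}[Th.~\ref{product}]\label{intro3}
Let $A_0,A_1,A_2$ be arbitrary sets of automorphic representations of $G$ of bounded level. If the set of locally distinguished triples in $A_0\times A_1\times A_2$ is thick, then $\cP$ is nonzero on one of them.
\end{theo}

We now describe the proofs. The starting point for Theorem \ref{intro2} is the observation of Wan, Xiao and Zhang (\cite{WXZ}) that, for a very ramified character, $U_p$ is close to a block diagonal matrix whose $j$-th block accounts for the slopes between $j$ and $j+1$. We show that, in a suitable basis, the eigenforms of weight $2m+2$ and slope in $(j,j+1]$ depend $p$-adic analytically on \emph{both} $j$ and $m$. The period of three such families is not an analytic function of the six variables. It is however a linear combination, with analytic coefficients, of $27$ explicit functions, and the module that they generate is stable under shifts of the slopes. Such a function satisfies linear recurrences. Following the method of B\'ezivin (\cite{Be}) and Methfessel (\cite{Me}) for holonomic sequences, we use Szemer\'edi's theorem to propagate a thick set of zeros down to bounded slopes. There the period is analytic in the weights, hence vanishes identically, and this gives the product set.

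For Theorem \ref{intro3}, the sum of $|\cP|^2$ over $A_0\times A_1\times A_2$ is the integral of the product of the kernels of three spectral projectors. Although the $A_i$ are arbitrary, we show that, up to a small error in the sup norm, each kernel only depends on the limiting distribution of the local components of the elements of $A_i$ (Proposition \ref{sup}). We use the Hecke relation which underlies the amplifier of \cite{IS1}. The statement is related to quantum ergodicity for averaging operators on the sphere (\cite{BLL}) and to the fact that the radial algebra of a free group is maximal abelian (\cite{Py}). What remains is a local integral, which is positive.

We conclude with some notation. We fix an isomorphism $\overline\Q_p\cong\C$ and normalize the valuation by $\val(p)=1$. On a Tate algebra $\val$ is the Gauss valuation, and the valuation of a matrix is the minimum over its entries. We let $E$ be a finite extension of $\Q_p$ containing the values of $\chi$, which we enlarge when needed. The index $i$ runs over $\{0,1,2\}=\Z/3\Z$. By the theorems of Strassmann and Fubini, a nonzero element of $E\langle x_1,\dots,x_d\rangle$ vanishes on a closed subset of $\Z_p^d$ of measure zero, hence on a subset of $\Z^d$ of density zero. We use this without further mention.

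\section{Trilinear periods}

We recall the link between central values and periods, state the two key results (Theorems \ref{structure} and \ref{product}) and deduce Theorem \ref{intro1}.

\subsection{Recollections}\label{recall}

We collect the results that we need on triple products.

Let $B$ be a definite quaternion algebra over $\Q$, $G:=B^\times/\mathbb{G}_m$ and $[G]:=G(\Q)\backslash G(\A)$. For an automorphic representation $\pi$ of $G$ we define $m(\pi)$ by $\dim\pi_\infty=2m(\pi)+1$. If $U\subset G(\A_f)$ is compact open, $\cA_U$ is the set of $\pi$ with $\pi^U\neq0$ and $m(\pi)\geq1$. It has $O(m)$ elements with $m(\pi)=m$. By the Jacquet--Langlands correspondence these $\pi$ correspond to newforms of weight $2m(\pi)+2$. They satisfy strong multiplicity one and are tempered at all places (\cite{De}, \cite{Car}). The \emph{period} of a triple is the trilinear form
$$\cP(\phi_0,\phi_1,\phi_2):=\int_{[G]}\phi_0\phi_1\phi_2,\qquad \phi_i\in\pi_i.$$
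It is zero if the triple is not balanced. We use the following facts.
\begin{enumerate}
\item[(a)] (\cite{Pr1}) Three tempered irreducible representations of $\PGL_2(\Q_\ell)$, one of which is a principal series, have a nonzero invariant trilinear form. If all three are unramified, it is nonzero on the spherical vectors.
\item[(b)] (\cite{Pr1}, \cite{Pr2}) A balanced triple on $\PGL_2$ with root number $+1$ is the transfer of a locally distinguished triple on $G$, for a unique definite $B$.
\item[(c)] (\cite{HK}, \cite{Ic}) If $L(\frac12,\pi_0\times\pi_1\times\pi_2)=0$ then $\cP=0$.
\item[(d)] (\cite{Ic}, \cite[\S\S6.2, 6.4]{SV}) For tempered irreducible representations of $G(\Q_\ell)$, the integral over $G(\Q_\ell)$ of the product of three matrix coefficients converges absolutely and defines a positive semi-definite hermitian form on the tensor product. This form is nonzero exactly on the vectors which are not killed by every invariant trilinear form.
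\end{enumerate}

\subsection{Forms of type $\chi$}\label{type}

We give a $p$-adic model for the automorphic forms and a test vector at $p$. Here and in \S\S\ref{families}--\ref{zeros}, $B$ is split at $p$ and we identify $G(\Q_p)$ with $\PGL_2(\Q_p)$.

Let $V_m$ be the dual of the space of polynomials of degree $\leq2m$ in $\overline\Q_p[x]$. The group $\PGL_2(\Q_p)$ acts on it by $(gw)(\phi):=w\big(g'(x)^{-m}\phi(gx)\big)$, where $g'$ is the derivative of the homography $g$. Let $(w_l)_{0\leq l\leq 2m}$ be the basis dual to $(x^l)$, and $w_l:=0$ for other $l$. With $X_+:=\smat0100$, $X_-:=\smat0010$ and $H:=\smat100{-1}$ we have
\begin{equation}\label{lie}
X_+w_l=(l+1)w_{l+1},\quad X_-w_l=(2m-l+1)w_{l-1},\quad \diag(u,1)w_l=u^{l-m}w_l.
\end{equation}
If $\bm=(m_0,m_1,m_2)$ is balanced, the invariant trilinear form $\tau$ on $V_{m_0}\otimes V_{m_1}\otimes V_{m_2}$ is, up to a scalar, the evaluation at $\prod_i(x_i-x_{i+1})^{m_i+m_{i+1}-m_{i+2}}$. Let
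$$\rho:=\smat11{-3}1\in\PGL_2(\Z_p),$$
which has order $3$ and permutes $0,1,-1$ cyclically. Since $(1-3y)(\rho y-x)=1+y-x+3xy$, we can normalize $\tau$ so that
\begin{equation}\label{tau}
\tau(v_0,\rho v_1,\rho^2v_2)=(v_0\otimes v_1\otimes v_2)\Big(\prod_i(1+x_{i+1}-x_i+3x_ix_{i+1})^{m_i+m_{i+1}-m_{i+2}}\Big).
\end{equation}

The space of smooth functions $\Psi:G(\A_f)\to V_m$ such that $\Psi(\gamma g)=\gamma\Psi(g)$ for $\gamma\in G(\Q)$ is the direct sum of the $\pi_f$ with $m(\pi)=m$. The period of a balanced triple is zero if and only if the form
$$\cP_f(\Psi_0,\Psi_1,\Psi_2):=\int_{G(\Q)\backslash G(\A_f)}\tau\big(\Psi_0(g),\Psi_1(g),\Psi_2(g)\big)\,dg$$
is zero on $\pi_{0,f}\otimes\pi_{1,f}\otimes\pi_{2,f}$ (we use the invariant probability measure).

Let $r:=\lceil n/2\rceil$, $r':=\lfloor n/2\rfloor\geq5$, $t:=\diag(p,1)$ and
$$J:=\left\{\smat abc1,\ a\in\Z_p^\times,\ b\in p^r\Z_p,\ c\in p^{r'}\Z_p\right\}\subset\PGL_2(\Z_p).$$
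We view $\chi$ as the character $\smat abc1\mapsto\chi(a)$ of $J$. On the $(J,\chi)$-eigenspace of a smooth representation we have the Hecke operator $U_p:=\sum_{b=0}^{p-1}\smat p{p^rb}01$ attached to $JtJ$, and the operator $U_p^*$ attached to $Jt^{-1}J$, which is its adjoint if the representation is unitary.

For a smooth character $\delta$ of $\Q_p^\times$, let $I(\delta)$ be the principal series realized on sections over $\mathbb{P}^1(\Q_p)$, with the action $(g^{-1}\phi)(x)=\delta(g'(x))^{-1}\phi(gx)$. Let $\pi_p$ be irreducible and tempered, with a nonzero $(J,\chi)$-eigenvector. A twist of $\pi_p$ then has conductor dividing $p^n$ and a central character of conductor $p^n$. By the theory of newforms (\cite{Cas}), the eigenspace is a line and $\pi_p\cong I(\delta)$ with $\delta|_{\Z_p^\times}=\chi$ and $|\delta(p)|=\sqrt p$. This line is spanned by the characteristic function $\phi^\circ$ of $p^r\Z_p$, and $U_p\phi^\circ=\delta(p)\phi^\circ$. In particular
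\begin{equation}\label{AL}
U_pU_p^*=p.
\end{equation}

\begin{lemm}\label{test}
Let $I(\delta_0),I(\delta_1),I(\delta_2)$ be as above. A nonzero invariant trilinear form on their tensor product is nonzero on $\phi^\circ\otimes\rho\phi^\circ\otimes\rho^2\phi^\circ$.
\end{lemm}
\begin{proof}
The non-open orbits in $\mathbb{P}^1(\Q_p)^3$ carry no invariant functional. Indeed, this would require $\delta_i\delta_{i+1}\delta_{i+2}^{-1}=1$ for the orbit $x_i=x_{i+1}\neq x_{i+2}$, and $\delta_0\delta_1\delta_2=|\cdot|^{-1}$ for the diagonal, and both contradict $|\delta_i(p)|=\sqrt p$. The form is therefore nonzero on sections with compact support in the open orbit. The group acts simply transitively on this orbit, so the form is given there by a Haar measure, after division by the invariant section $\prod_i(\delta_i\delta_{i+1}\delta_{i+2}^{-1})(x_i-x_{i+1})$. Our vector is supported in the open orbit. The pullback of the invariant section to $(p^r\Z_p)^3$ by $(1,\rho,\rho^2)$ is a constant times
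$$\chi\Big(\prod_i(1+x_{i+1}-x_i+3x_ix_{i+1})\Big).$$
The product has no linear term, so it lies in $1+p^{2r}\Z_p$, where $\chi$ is trivial. We are thus integrating a nonzero constant over a nonempty compact open set.
\end{proof}

Fix a compact open $U^p=\prod_{\ell\ne p}U_\ell\subset G(\A_f^p)$ with one torsion-free factor. Let $S_m$ be the space of $\Psi$ as above which are fixed by $U^p$ and are $(J,\chi)$-eigenvectors. Let $\cA_\chi$ be the set of $\pi$ with $m(\pi)\geq1$ which contribute to some $S_m$. The \emph{slope} of $\pi\in\cA_\chi$ is the valuation $\val(p^m\delta(p))$ of the eigenvalue of $p^mU_p$ on $\pi_f\cap S_m$.

Choose representatives $z_1,\dots,z_h$ of $G(\Q)\backslash G(\A_f)/U^pJ$ and set $\Phi(g):=g_p^{-1}\Psi(g)$. The stabilizers are trivial, so $\Psi\mapsto(\Phi(z_s))_s$ identifies $S_m$ with $V_m^h$, and
\begin{equation}\label{value}
\Phi(\gamma z_suk)=\chi(k)k^{-1}\Phi(z_s)\qquad(\gamma\in G(\Q),\ u\in U^p,\ k\in J).
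\end{equation}
It follows that $U_p$, $U_p^*$ and the Hecke operators $T_\ell$ at the unramified primes are given by $h\times h$ matrices \emph{independent of $m$}, whose entries are $\cO_E$-linear combinations of elements of $JtJ$, $Jt^{-1}J$ and $J$ respectively.

\subsection{Proof of the main result}

We state the two theorems which occupy the rest of the paper, and we combine them. The first is proved in \S\S\ref{families}--\ref{zeros} and the second in \S\ref{arch}.

\begin{theo}\label{structure}
Let $Z\subseteq\cA_\chi^3$ be a thick set of balanced triples on which $\cP$ vanishes. There are subsets $A_i\subseteq\cA_\chi$ such that $\cP$ vanishes on every triple in $A_0\times A_1\times A_2$ and $Z\cap(A_0\times A_1\times A_2)$ is thick.
\end{theo}

\begin{theo}\label{product}
Let $B$ be any definite quaternion algebra over $\Q$, $U\subset G(\A_f)$ a compact open subgroup and $A_i\subseteq\cA_U$. If the set of locally distinguished triples in $A_0\times A_1\times A_2$ is thick, then $\cP$ is nonzero on one of them.
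\end{theo}

\begin{coro}\label{main}
Theorem \ref{intro1} holds.
\end{coro}
\begin{proof}
Suppose that the balanced triples with root number $+1$ and vanishing central value form a thick set. The algebras $B$ given by (b) have discriminant dividing $N$, so a thick subset comes from a single $B$, which is split at $p$. For $U^p$ small enough in terms of $N$, we obtain a thick set $Z\subseteq\cA_\chi^3$ of locally distinguished triples, and $\cP$ vanishes on $Z$ by (c). The sets $A_i$ of Theorem \ref{structure} then contradict Theorem \ref{product}.
\end{proof}

\section{Families with varying slope}\label{families}

We show that most elements of $\cA_\chi$ belong to finitely many families which are analytic in the weight and in the slope (Proposition \ref{cover}).

\subsection{Interpolation of the Hecke operators}

We write the Hecke operators as matrices indexed by $\Z$ with analytic entries.

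A \emph{class} of modulus $q=(p-1)p^e$, where $e\geq1$, is a set
$$\cC=\{(j,m)\in\Z^2,\ (j,m)\equiv(j^\circ,m^\circ)\bmod q,\ 0\leq j\leq2m\}.$$
We view the Tate algebra $R_\cC:=E\langle(j-j^\circ)/p^e,(m-m^\circ)/p^e\rangle$ as a ring of functions on $\cC$. For $u\in\Z_p^\times$ it contains $u^{j-m}$, which is congruent to $u^{j^\circ-m^\circ}$ modulo $p^2$. For $(j,m)\in\cC$ and $\alpha\geq 0$ we set
$$e_\alpha:=X_+^\alpha w_j,\qquad e_{-\alpha}:=X_-^\alpha w_j.$$
Thus, for $\alpha\in\Z$, the vector $e_\alpha\in V_m$ is a nonzero multiple of $w_{j+\alpha}$ if $0\leq j+\alpha\leq2m$, and is zero otherwise. By (\ref{lie}), $X_+X_-$ and $X_-X_+$ act on $w_l$ by $l(2m-l+1)$ and $(l+1)(2m-l)$. Hence we have, on all of $\cC$,
\begin{equation}\label{poly}
X_\pm e_\alpha\in\Z[j,m]\,e_{\alpha\pm1},\qquad He_\alpha=2(j+\alpha-m)e_\alpha.
\end{equation}

For $s\in\{0,1\}$, an element $g\in Jt^sJ$ can be written
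\begin{equation}\label{iwahori}
g=\exp(bX_+)\,\diag(p^su,1)\,\exp(cX_-),\qquad u\in\Z_p^\times,\ b,c\in p^5\Z_p.
\end{equation}

\begin{lemm}\label{matrix}
There are $g_{\alpha\beta}\in R_\cC$ such that $p^{s(m-j)}ge_\beta=\sum_\alpha g_{\alpha\beta}e_\alpha$ on $\cC$ for all $\beta\in\Z$, and
$$\val\big(g_{\alpha\beta}-1_{\alpha=\beta}\,p^{s\alpha}u^{j^\circ-m^\circ+\alpha}\big)\geq s\min(\alpha,\beta)+\max\big(2,\tfrac92|\alpha-\beta|\big).$$
\end{lemm}
\begin{proof}
Expand the exponentials in (\ref{iwahori}). By (\ref{poly}) we can take for $g_{\alpha\beta}$ a sum, over the $a,a'\geq0$ with $\alpha-a=\beta-a'=:\nu$, of elements of
$$\frac{b^a}{a!}\,\frac{c^{a'}}{a'!}\,p^{s\nu}u^{j-m+\nu}\,\Z[j,m].$$
Put $k:=\min(a,a')$, so that $\nu=\min(\alpha,\beta)-k$ and $a+a'=|\alpha-\beta|+2k$. As $\val(a!)\leq a/2$, this term has valuation at least $s\min(\alpha,\beta)+\frac92|\alpha-\beta|+8k$. The term with $a=a'=0$ is $p^{s\alpha}u^{j-m+\alpha}$.
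\end{proof}

We apply the lemma to the entries of $U_p$. We find that $p^{m-j}U_p$ is given by a matrix $D+D'$, made of $h\times h$ blocks indexed by $\Z\times\Z$, where $D$ is block diagonal with blocks $p^\alpha C_\alpha$, $C_\alpha\in{\rm M}_h(\cO_E)$, and
\begin{equation}\label{error}
\val(D'_{\alpha\beta})\geq\min(\alpha,\beta)+\max\big(2,\tfrac92|\alpha-\beta|\big).
\end{equation}
The reduction of $C_\alpha$ modulo the maximal ideal only depends on $j^\circ-m^\circ+\alpha$ modulo $p-1$. The next lemma uses (\ref{AL}) in the same way as \cite{WXZ}.

\begin{lemm}\label{inverse}
The matrix $C_\alpha$ is invertible and $pC_\alpha^{-1}$ is integral.
\end{lemm}
\begin{proof}
Choose $(j,m)\in\cC$ with $0\leq l:=j+\alpha\leq2m$ and use the basis $(w_{l'})$ of $V_m$. The computation of Lemma \ref{matrix}, applied to (\ref{iwahori}) and to its inverse, shows that the $(l,l')$ block of $p^mU_p$ and the $(l',l)$ block of $p^{-m}U_p^*$ have valuations at least
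$$\min(l,l')+\tfrac92|l-l'|\quad\text{and}\quad-\max(l,l')+\tfrac92|l-l'|.$$
The $(l,l)$ block of $p^mU_p$ is $p^lC_\alpha$ modulo $p^{l+2}$, and that of $p^{-m}U_p^*$ is $p^{-l}C^*$ with $C^*$ integral. The $(l,l)$ block of (\ref{AL}) thus gives $C_\alpha C^*\equiv p$ modulo $p^2$.
\end{proof}

Let $d(\alpha):=\max(\alpha-1,-\alpha)$ be the distance from $\alpha$ to $\{0,1\}$. A \emph{series} is a sequence $y=(y_\alpha)_{\alpha\in\Z}$ in $R_\cC^h$ such that
$$\val^*(y):=\inf_\alpha\big(\val(y_\alpha)-\tfrac94d(\alpha)\big)>-\infty.$$
Its value at $(j,m)\in\cC$ is the finite sum $y(j,m):=\sum_\alpha y_\alpha(j,m)e_\alpha\in S_m$. By Lemma \ref{matrix} the elements of $J$, and hence the $T_\ell$, define operators on series which are compatible with taking values.

\subsection{Separating the slopes}

We interpolate the part of $S_m$ of slope in $(j,j+1]$.

Write $\cO_E^h=\cE_\alpha^0\oplus\cE_\alpha^+$, where $C_\alpha$ is invertible on $\cE_\alpha^0$ and topologically nilpotent on $\cE_\alpha^+$. We view $\cE:=\cE_0^+\oplus\cE_1^0$ as a module of series concentrated in degrees $0$ and $1$. Let $P$ be the projection of series onto $\cE\otimes R_\cC$ and $D_\cE$ the restriction of $D$ to $\cE$. By Lemma \ref{inverse}, $D_\cE$ is integral and topologically nilpotent, and $pD_\cE^{-1}$ is integral.

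\begin{prop}\label{block}
There are a linear map $Y$ from $\cE\otimes R_\cC$ to series and an endomorphism $\Lambda$ of $\cE\otimes R_\cC$ such that $PY=1$, $(D+D')Y=Y\Lambda$ and $\Lambda\equiv D_\cE$ modulo $p^2$.
\end{prop}
\begin{proof}
Write $Y=\iota+Y'$, where $\iota$ is the inclusion and $PY'=0$. The equation amounts to $\Lambda=D_\cE+PD'Y$ and
\begin{equation}\label{sylvester}
DY'-Y'D_\cE=-(1-P)D'Y+Y'PD'Y.
\end{equation}
We first solve $DY'-Y'D_\cE=F$ on each summand of $\ker P$. On $\cE_1^+$ and in degrees $\alpha\geq2$, the matrix $p^{-1}D$ is integral and topologically nilpotent, and we take $Y'=-\sum_{k\geq0}D^kFD_\cE^{-k-1}$. On $\cE_0^0$ and in degrees $\alpha\leq-1$, we have $\val(D^{-1})\geq\max(0,-\alpha-1)$, and we take $Y'=\sum_{k\geq0}D^{-k-1}FD_\cE^k$. In all cases
\begin{equation}\label{loss}
\val(Y'_\alpha)\geq\val(F_\alpha)-\min(\alpha,0)-1.
\end{equation}
This turns (\ref{sylvester}) into a fixed point problem on the ball $\val^*(Y')\geq0$. Put $k:=|\alpha-\beta|$. We have $\min(\alpha,\beta)\geq\min(\alpha,0)-k$ and $|d(\alpha)-d(\beta)|\leq k$. By (\ref{error}) and (\ref{loss}), the linear term therefore increases $\val^*$ by at least
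$$\min_{k\geq0}\Big(\max\big(2,\tfrac92k\big)-k-1-\tfrac94k\Big)=\tfrac14.$$
Also (\ref{error}) gives $\val(PD'Y)\geq2+\val^*(Y)$, so the quadratic term gains at least $1$. The map is a contraction of the ball, and its fixed point has the required properties.
\end{proof}

Let $(j,m)\in\cC$ with $j<2m$. As $e_0,e_1\neq0$ and $PY=1$, the map $Y(j,m):\cE\otimes\overline\Q_p\to S_m$ is injective. The eigenvalues of $\Lambda(j,m)$ have valuation in $(0,1]$, because $\Lambda$ is topologically nilpotent and $p\Lambda^{-1}$ is integral. The image of $Y(j,m)$ thus lies in the part $S_{j,m}$ of $S_m$ of slope in $(j,j+1]$. We call $(j,m)$ \emph{regular} if $j<2m$ and this image is all of $S_{j,m}$.

\begin{lemm}\label{regular}
For each $m$, all but $O(1)$ of the pairs $(j,m)$ with $0\leq j\leq 2m$ are regular, and the sum of the $S_{j,m}$ over the regular pairs has codimension $O(1)$ in $S_m$.
\end{lemm}
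\begin{proof}
The rank of $\cE_\alpha^0$ is a function $h^0(j-m+\alpha)$ of $j-m+\alpha$ alone, and $\cE$ has rank $h-h^0(j-m)+h^0(j-m+1)\leq2h$. Summing over $0\leq j<2m$, we see that the images of the $Y(j,m)$ have total dimension at least $(2m-1)h=\dim S_m-2h$. Both statements follow.
\end{proof}

\subsection{Families of eigenforms}

We diagonalize the Hecke operators locally on a class.

\begin{defi}
A \emph{family} is a class $\cC$ together with a series $y$ such that, for every regular $(j,m)\in\cC$, the value $y(j,m)$ is a nonzero vector in some $\pi(j,m)\in\cA_\chi$ of slope in $(j,j+1]$.
\end{defi}

The map $(j,m)\mapsto\pi(j,m)$ is injective, and a family can be restricted to any subclass.

\begin{prop}\label{cover}
For every $\eta>0$ there are finitely many families which contain all but at most $\eta M^2+O(M)$ of the $\pi\in\cA_\chi$ with $m(\pi)\leq M$.
\end{prop}
\begin{proof}
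Let $\cC$ be one of the finitely many classes of modulus $p(p-1)$, and let $\mathbb{T}$ be the $R_\cC$-algebra of endomorphisms of $\cE\otimes R_\cC$ generated by the $PT_\ell Y$. At a regular point $PT_\ell Y$ specializes to the action of $T_\ell$ on $S_{j,m}$. These operators commute and are semisimple, and the regular points have density one in $\cC$. So $\mathbb{T}$ is commutative and reduced. It is finite and torsion-free over $R_\cC$, hence \'etale over $R_\cC[1/f]$ for some $f\neq0$.

Consider a $\Z_p$-point where $f\neq0$. After enlarging $E$, this \'etale algebra splits over a small polydisc around the point, and over a smaller one the eigenspaces are free. We get a subclass $\cC'$ and a basis of $\cE\otimes R_{\cC'}$ made of eigenvectors for $\mathbb{T}$. By strong multiplicity one their images under $Y$ are families, and for regular $(j,m)\in\cC'$ every $\pi$ contributing to $S_{j,m}$ occurs in one of them. The zero set of $f$ has measure zero, so finitely many such $\cC'$ cover all of $\cC$ except for an arbitrarily small proportion. We conclude by Lemma \ref{regular} and the bound ${\rm rk}\,\cE\leq2h$.
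\end{proof}

\section{The zero set of the period}\label{zeros}

We prove Theorem \ref{structure}. We fix three families $(\cC_i,y_i)$ with the same modulus $q$. Let $\cX$ be the set of $(\bj,\bm)\in\cC_0\times\cC_1\times\cC_2$ with $\bm$ balanced, and let $R$ be the completed tensor product of the $R_{\cC_i}$. It is a Tate algebra in six variables, hence a noetherian domain. A subset of $\cX$ is called thick if the number of its points with all $m_i\leq M$ is not $o(M^6)$.

\subsection{A finitely generated module of functions}

We show that all the periods of the three families lie in one finitely generated $R$-module of functions on $\cX$.

For $\ba\in\Z^3$ we define a function on $\cX$ by
$$W_\ba(\bj,\bm):=\tau(e_{\alpha_0},\rho e_{\alpha_1},\rho^2e_{\alpha_2}),$$
where $e_{\alpha_i}$ is taken at $(j_i,m_i)$. Let $\cN$ be the $R$-module of functions generated by the $27$ functions $W_\bb$ with $\bb\in\{-1,0,1\}^3$.

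\begin{lemm}\label{finite}
Let $\psi(\ba):=\sum_i\max(|\alpha_i|-1,0)$. Then $W_\ba$ is a linear combination of these $27$ functions with coefficients in $p^{-2\psi(\ba)}\Z_p[\bj,\bm]$.
\end{lemm}
\begin{proof}
The map sending $X$ to $q_X(v):=\det(Xv,v)$ identifies $\mathfrak{sl}_2(\Z_p)$ with the module of binary quadratic forms over $\Z_p$. Up to units, the coefficients of $X_+$ and $X_-$ in $\Ad(\rho^{-i})X$ are the values of $q_X$ at $\rho^i\binom01$ and $\rho^i\binom10$. Up to units these six vectors are
$$\textstyle\binom01,\ \binom11,\ \binom{-1}1\quad\text{and}\quad\binom10,\ \binom1{-3},\ \binom13,$$
and the determinant of any two of them has valuation at most $1$. Given three of them, a suitable product of two linear forms thus gives $X\in p^{-2}\mathfrak{sl}_2(\Z_p)$ such that $q_X$ is a unit at the first and vanishes at the other two.

We argue by induction on $\psi(\ba)$, the case $\psi(\ba)=0$ being clear. Assume for instance $|\alpha_0|\geq2$, and choose signs $\epsilon_i$ with $\epsilon_i\alpha_i\geq0$. By the above there is $X$ such that
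$$\Ad(\rho^{-i})X=a_iX_{\epsilon_i}+b_iX_{-\epsilon_i}+c_iH,\qquad (a_0,a_1,a_2)=(1,0,0),\quad b_i,c_i\in p^{-2}\Z_p.$$
Let $\ba':=\ba-(\epsilon_0,0,0)$, so $\psi(\ba')=\psi(\ba)-1$. We write that $\tau$ kills $X(e_{\alpha'_0}\otimes\rho e_{\alpha'_1}\otimes\rho^2e_{\alpha'_2})$. The term coming from $a_0$ is $W_\ba$. By (\ref{poly}) each of the other terms lies in $p^{-2}\Z_p[\bj,\bm]W_{\ba''}$, where $\ba''$ equals $\ba'$ or is obtained from it by subtracting $\epsilon_i$ from the $i$-th coordinate. This moves the coordinate towards $0$, or from $0$ to $\pm1$. Hence $\psi(\ba'')\leq\psi(\ba')$ and the induction hypothesis applies.
\end{proof}

For $\mathbf{g}\in G(\A_f^p)^3$ we set
$$F_{\mathbf g}(\bj,\bm):=\cP_f\big(g_0\,y_0(j_0,m_0),\ g_1\rho\,y_1(j_1,m_1),\ g_2\rho^2\,y_2(j_2,m_2)\big),$$
where $g_i\rho^i\in G(\A_f)$ acts by right translation. We call a point of $\cX$ regular if its three components are. By Lemma \ref{test}:
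\begin{equation}\label{criterion}
\text{at a regular point, $\cP$ vanishes on $(\pi_i(j_i,m_i))_i$ if and only if all $F_{\mathbf g}$ vanish.}
\end{equation}
For a function $F$ on $\cX$, let $\sigma_iF$ be the function obtained by replacing $j_i$ by $j_i-q$ and multiplying by $\prod_{s=1}^q(2m_i-j_i+s)$, with $\sigma_iF:=0$ where $j_i<q$. The operators $\sigma_i$ commute, and $\sigma_i$ is semilinear for the automorphism $j_i\mapsto j_i-q$ of $R$. It is essential that \emph{the multiplier does not vanish on $\cX$}.

\begin{prop}\label{module}
\begin{enumerate}
\item[(i)] All the functions $F_{\mathbf g}$ belong to $\cN$.
\item[(ii)] The module $\cN$ is stable under the $\sigma_i$.
\item[(iii)] For $F\in\cN$ and fixed $\bj$, the function $\bm\mapsto F(\bj,\bm)$ is given by an element of the Tate algebra in the variables $(m_i-m_i^\circ)/p^e$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The integrand defining $F_{\mathbf g}$ is invariant under an open subgroup which does not depend on $(\bj,\bm)$. By the invariance of $\tau$, the function $F_{\mathbf g}$ is therefore a fixed finite $\Q$-linear combination of terms
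$$\tau\big(\Phi_0(xg_0),\ \rho\,\Phi_1(xg_1\rho),\ \rho^2\,\Phi_2(xg_2\rho^2)\big),\qquad x\in G(\A_f),$$
where $\Phi_i$ is attached to $y_i(j_i,m_i)$ as in \S\ref{type}. By (\ref{value}) and Lemma \ref{matrix}, each $\Phi_i(xg_i\rho^i)$ is a coordinate of the value of a series. Hence $F_{\mathbf g}=\sum_\ba f_\ba W_\ba$ with $f_\ba\in R$ and $\val(f_\ba)\geq\frac94\sum_i|\alpha_i|-O(1)$. As $\frac94>2$, substituting the expressions of Lemma \ref{finite} gives convergent series in $R$.

(ii) By (\ref{lie}) we have $X_-^qw_j=\prod_{s=1}^q(2m-j+s)\,w_{j-q}$. So $\sigma_iW_\ba$ is obtained by replacing $e_{\alpha_i}=X_\pm^{|\alpha_i|}e_0$ by $X_\pm^{|\alpha_i|}e_{-q}$. It lies in $\cN$ by (\ref{poly}) and Lemma \ref{finite}.

(iii) For fixed $\bj$, it follows from (\ref{lie}) and (\ref{tau}) that $W_\bb$ is a polynomial in $\bm$.
\end{proof}

\subsection{Propagation of zeros}

We prove a weak Skolem--Mahler--Lech theorem for $\cN$ and finish the proof of Theorem \ref{structure}.

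We use the multidimensional Szemer\'edi theorem (\cite{FK}): given a finite set $\Sigma\subset\Z^3$ and $\eta>0$, there is $b_0$ such that every subset of density $\geq\eta$ of a cube of side $b_0$ in $\Z^3$ contains a translate of $b\Sigma$ for some $1\leq b\leq b_0$.

\begin{prop}\label{SML}
Let $\cN_0\subseteq\cN$ be a submodule whose elements vanish on a thick set $Z\subseteq\cX$. There are $b\geq1$ and $\bj^*\in\Z^3$ such that the elements of $\cN_0$ vanish on
$$\cX^*:=\{(\bj,\bm)\in\cX,\ \bj\equiv\bj^*\bmod bq\}$$
and $Z\cap\cX^*$ is thick.
\end{prop}
\begin{proof}
Fix $b\geq1$ and define $\cN_{k+1}:=\cN_k+\sum_i\sigma_i^b\cN_k\subseteq\cN$. As $\cN$ has rank at most $27$, the quotient $\cN_{k+1}/\cN_k$ is torsion for some $k\leq27$. By semilinearity the same then holds for all larger $k$. The union $\cN_\infty$ of the $\cN_k$ is finitely generated, so there is a nonzero $f_b\in R$ with
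\begin{equation}\label{recurrence}
f_b\,\cN_\infty\subseteq\cN_{27}.
\end{equation}

Let $\Sigma:=\{-\mathbf a,\ \mathbf a\in\Z_{\geq0}^3,\ a_0+a_1+a_2\leq27\}$, which does not depend on $b$, and let $Z_b$ be the set of $(\bj,\bm)$ such that $(\bj+bq\Sigma)\times\{\bm\}\subseteq Z$. We claim that $Z_b$ is thick for some $b$. There is $c>0$ such that $Z$ has at least $cM^6$ points with all $m_i\leq M$, for infinitely many $M$. Take $\eta$ small in terms of $c$ and the corresponding $b_0$. For each $\bm$, cut the coset of $q\Z^3$ in which $\bj$ varies into cubes with $b_0^3$ points. For large $M$ there are $O(M^6/b_0^3)$ relevant cubes, so $\gg M^6/b_0^3$ of them meet $Z$ with density at least $\eta$. Each of these contains a point of some $Z_b$ with $b\leq b_0$, which proves the claim.

Remove from $Z_b$ the zeros of $f_b$, and then restrict to a suitable residue class $\bj^*$ modulo $bq$. We obtain a thick set $Z'\subseteq Z\cap\cX^*$. At a point $(\bj,\bm)\in Z'$ the elements of $\cN_{27}$ vanish, hence so do those of $\cN_\infty$ by (\ref{recurrence}). Since the multipliers in the $\sigma_i$ do not vanish, the elements of $\cN_0$ vanish at every $(\bj',\bm)\in\cX^*$ with $j'_i\leq j_i$ for all $i$.

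Now fix $\bj'\equiv\bj^*$ in $\Z_{\geq0}^3$ and $F\in\cN_0$. The points of $Z'$ with $j_i\geq j'_i$ for all $i$ still form a thick set, so their components $\bm$ form a subset of $\Z_{\geq 0}^3$ of positive upper density. The function $F(\bj',\cdot)$ vanishes on this subset. By Proposition \ref{module}(iii) it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
We apply Proposition \ref{cover} with $\eta$ small in terms of $Z$, and pass to subclasses with a common modulus. We find three families such that the set $\widetilde Z$ of regular points of $\cX$ whose triple lies in $Z$ is thick. By (\ref{criterion}) and Proposition \ref{module}(i), we can apply Proposition \ref{SML} to $\widetilde Z$ and to the module generated by all the $F_{\mathbf g}$. Let
$$A_i:=\{\pi_i(j,m),\ (j,m)\in\cC_i\text{ regular},\ j\equiv j_i^*\bmod bq\}.$$
A balanced triple in $A_0\times A_1\times A_2$ comes from a regular point of $\cX^*$, so its period vanishes by (\ref{criterion}). The period of an unbalanced triple always vanishes. Finally the thick set $\widetilde Z\cap\cX^*$ injects into $Z\cap(A_0\times A_1\times A_2)$.
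\end{proof}

\section{Periods on product sets}\label{arch}

We prove Theorem \ref{product}. This section does not use \S\S\ref{families}--\ref{zeros}.

\subsection{Kernels and local limits}\label{kernels}

We make some reductions, and compute the sum of the squares of the periods against continuous functions of the local components.

We may assume $U=\prod_\ell U_\ell$. Let $\cS_0$ be a nonempty finite set of primes outside which $B$ is split and $U_\ell=\PGL_2(\Z_\ell)$. Let $\Omega_\ell$ be the set of tempered irreducible representations of $G(\Q_\ell)$ with a nonzero $U_\ell$-fixed vector. It is a compact space, made of finitely many isolated points (the discrete series) and finitely many intervals and circles (the principal series). Let $\Omega_\infty:=[0,1]$.

For $\ell\in\cS_0$ we partition $\Omega_\ell$ into the individual discrete series and the set of all principal series. By (a), local distinction at $\ell$ only depends on the parts in which the three components lie. After shrinking the $A_i$ we may thus assume that the components at $\ell\in\cS_0$ of the elements of $A_i$ lie in a compact set $\Omega_{\ell,i}$, and that every triple in $\prod_i\Omega_{\ell,i}$ has a nonzero invariant trilinear form. The triples for which $\bm/M$ is within $\eta$ of the boundary of the balanced cone number $O(\eta M^6)$. So there are also closed intervals $\Omega_{\infty,i}\subset(0,1]$, whose product lies in the balanced cone, and a sequence of integers $M\to\infty$ along which each of the sets
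\begin{equation}\label{AiM}
A_i(M):=\{\pi\in A_i,\ m(\pi)/M\in\Omega_{\infty,i}\}
\end{equation}
has $\gg M^2$ elements. All limits below are taken along subsequences of this sequence.

For $\omega\in\Omega_\ell$ let $c_\omega(g)$ be the trace of the compression of $\omega(g)$ to $\omega^{U_\ell}$, and set
$$\mathcal I_\ell(\omega_0,\omega_1,\omega_2):=\int_{G(\Q_\ell)}c_{\omega_0}c_{\omega_1}c_{\omega_2}.$$
The function $\mathcal I_\ell$ is continuous, by dominated convergence. By (d) it is nonnegative, and it is positive exactly when some invariant trilinear form is nonzero on the $U_\ell$-fixed vectors. So $\mathcal I_\ell>0$ for $\ell\notin\cS_0$, by (a). By compactness we can shrink $U_\ell$ for $\ell\in\cS_0$, keeping the sets $\Omega_{\ell,i}$, so that
\begin{equation}\label{positive}
\mathcal I_\ell>0\quad\text{on}\quad\textstyle\prod_i\Omega_{\ell,i},
\end{equation}
and so that $U_\ell$ is torsion-free. From now on $U$ is fixed. We give volume $1$ to $G(\R)\cong{\rm SO}(3)$ and to each $U_\ell$. Then $[G]/U$ is a union of $h_U$ copies of $G(\R)$.

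Let $a$ be a function on $\cA_U$ with $|a|\leq1$, supported on $m(\pi)\leq M$. We define
$$K_a(x,y):=\sum_\pi a(\pi)\sum_\phi\phi(x)\overline{\phi(y)}\qquad(x,y\in[G]),$$
where $\phi$ runs over an orthonormal basis of $\pi^U$. By the Peter--Weyl theorem $\|K_a\|_\infty\ll M^3$ and $\|K_a\|_2^2\ll M^3$. For three such functions we set
\begin{equation}\label{I}
I(a_0,a_1,a_2):=M^{-6}\int_{[G]^2}K_{a_0}K_{a_1}K_{a_2}=M^{-6}\sum_{\pi_i}\prod_ia_i(\pi_i)\sum_{\phi_i}|\cP(\phi_0,\phi_1,\phi_2)|^2.
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{holder}
|I(a_0,a_1,a_2)|\ll\min_iM^{-3}\|K_{a_i}\|_\infty.
\end{equation}

Let $\Omega:=\Omega_\infty\times\prod_\ell\Omega_\ell$. A continuous function $b$ on $\Omega$ defines a function $b_M$ on $\cA_U$, equal to $b(m(\pi)/M,(\pi_\ell)_\ell)$ if $m(\pi)\leq M$ and to $0$ otherwise. Let $\mu^{\rm Pl}_\ell$ be the Plancherel measure. We define measures $\mu:=\prod_v\mu_v$ on $\Omega$ and $\nu:=\prod_v\nu_v$ on $\Omega^3$ by
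\begin{align*}
\mu_\infty&:=4h_U\,t^2\,dt,&\mu_\ell&:=\dim(\omega^{U_\ell})\,\mu_\ell^{\rm Pl},\\
\nu_\infty&:=8h_U\,t_0t_1t_2\,1_{\rm balanced}\,dt_0\,dt_1\,dt_2,&\nu_\ell&:=\mathcal I_\ell\cdot(\mu_\ell^{\rm Pl})^{\otimes3}.
\end{align*}
Call a function $f$ on $G(\Q_\ell)$ \emph{central} if it is the convolution of $1_{U_\ell}$ with an element of the Bernstein centre. It acts on $\omega^{U_\ell}$ by a scalar $\widehat f(\omega)$, and the functions $\widehat f$ are dense in $C(\Omega_\ell)$ by the Stone--Weierstrass theorem. The Plancherel formula gives, for central functions,
\begin{equation}\label{plancherel}
\int\widehat f\,d\mu_\ell=f(1),\qquad\int\widehat f_0\otimes\widehat f_1\otimes\widehat f_2\,d\nu_\ell=\int_{G(\Q_\ell)}f_0f_1f_2.
\end{equation}
In particular $\mu_\ell$ and $\nu_\ell$ are probability measures. The first part of the next lemma is well known (compare \cite{Se}).

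\begin{lemm}\label{continuous}
For continuous functions $b,b_0,b_1,b_2$ on $\Omega$ we have, as $M\to\infty$,
$$M^{-3}\sum_\pi b_M(\pi)\dim\pi^U\to\int b\,d\mu,\qquad I(b_{0,M},b_{1,M},b_{2,M})\to\int b_0\otimes b_1\otimes b_2\,d\nu.$$
\end{lemm}
\begin{proof}
By density and (\ref{holder}) we may assume that the functions have the form $\varphi\otimes\widehat f$, where $f=\prod_\ell f_\ell$ with $f_\ell$ central and $f_\ell=1_{U_\ell}$ for almost all $\ell$. Let $\theta_m$ be the character of the representation of ${\rm SO}(3)$ of dimension $2m+1$, and $\varphi_M:=\sum_{m=1}^M\varphi(m/M)(2m+1)\theta_m$. Then
$$K_{b_M}(x,y)=\sum_{\gamma\in G(\Q)}f(x_f^{-1}\gamma y_f)\,\varphi_M(x_\infty^{-1}\gamma y_\infty).$$
For $x_f,y_f$ in a fixed set of representatives, only finitely many $\gamma$ occur, independently of $M$. Outside any neighbourhood of $1$ we have $\varphi_M=O(M^2)$, and $\|\varphi_M\|_2^2=O(M^3)$. Integrating over the diagonal, we find that the sum in the statement is $h_Uf(1)\varphi_M(1)+O(M^2)$. This gives the first limit.

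In the product of three kernels, consider a term where $\gamma_0,\gamma_1,\gamma_2$ are not all equal. At each point one of its three factors is $O(M^2)$, so its integral is $O(M^5)$. The other terms unfold to
$$h_U\int_{G(\A_f)}f_0f_1f_2\cdot\sum_{\bm\ {\rm balanced}}\ \prod_i\varphi_i(m_i/M)(2m_i+1).$$
We conclude with (\ref{plancherel}).
\end{proof}

Let $(a_M)$ be a sequence of functions on $\cA_U$ with $|a_M|\leq1$, where $a_M$ is supported on $m(\pi)\leq M$. We say that it has \emph{local limit} $\overline a\in L^\infty(\mu)$ if
$$M^{-3}\sum_\pi a_M(\pi)b_M(\pi)\dim\pi^U\to\int\overline a\,b\,d\mu\qquad\text{for all }b\in C(\Omega).$$
By Lemma \ref{continuous} and the compactness of bounded sets of measures, a local limit exists along a subsequence. It takes values in $[0,1]$ if the $a_M$ do. The sequence $(b_M)$ has local limit $b$.

\subsection{A bound for the sup norm}

We show that the kernel of a sequence with small local limit is uniformly small.

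\begin{prop}\label{sup}
If $(a_M)$ has local limit $\overline a$, then
$$\limsup M^{-3}\|K_{a_M}\|_\infty\leq\|\overline a\|_{L^1(\mu)}.$$
\end{prop}
\begin{proof}
Let $\mathcal V:=G(\A_f)/U$. For $u,u'\in\mathcal V$ and $g\in G(\R)$ we set
$$k_M(u,u';g):=M^{-3}K_{a_M}\big((1,u),(g,u')\big).$$
The kernel is invariant under $G(\Q)^2$ on the left and under the diagonal $G(\R)$ on the right, so
\begin{equation}\label{equivariance}
k_M(\gamma u,\gamma'u';\gamma'g\gamma^{-1})=k_M(u,u';g)\qquad(\gamma,\gamma'\in G(\Q)).
\end{equation}
Passing to a subsequence, we find fixed $u_0,u'_0$ and a convergent sequence $g_M$ such that $|k_M(u_0,u_0';g_M)|$ tends to the limsup in the statement.

Fix a bi-invariant Riemannian distance on $G(\R)$. The function $k=k_M(u,u';\cdot)$ is a combination of matrix coefficients of representations of dimension $\leq2M+1$, with $\|k\|_\infty\ll1$ and $\|k\|_2^2\ll M^{-3}$. By Bernstein's inequality it is $O(M)$-Lipschitz. Moreover, for any $1/M$-separated set of points $z_s$,
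\begin{equation}\label{sieve}
\sum_s|k(z_s)|^2\ll M^3\sum_{d=0}^2M^{-2d}\|\nabla^dk\|_2^2\ll1,
\end{equation}
by Sobolev's inequality on the balls of radius $1/2M$ around the $z_s$.

Passing to a further subsequence, we may assume that $\kappa(u,u'):=\lim|k_M(u,u';g_M)|$ exists for all $u,u'$, and that $M\,{\rm dist}(\gamma'g_M\gamma^{-1},g_M)$ has a limit in $[0,\infty]$ for all $(\gamma,\gamma')\in G(\Q)^2$. The pairs for which this limit is finite form a subgroup $\cG$, and both projections $\cG\to G(\Q)$ are injective. We claim that
\begin{equation}\label{summable}
\sum_{O\in\cG\backslash\mathcal V^2}\ \sup_O\kappa^2<\infty.
\end{equation}
As $G(\Q)^2$ has finitely many orbits in $\mathcal V^2$, it is enough to consider finitely many points $(\gamma_su,\gamma'_su')$ in distinct $\cG$-orbits, with $u,u'$ fixed. The elements $z_s:=\gamma_s'^{-1}g_M\gamma_s$ are then $1/M$-separated for large $M$, and the claim follows from (\ref{equivariance}) and (\ref{sieve}).

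For $\ell\notin\cS_0$, the points of $\mathcal V$ which agree with a given one away from $\ell$ are the vertices of an $(\ell+1)$-regular tree. The adjacency operator $T_\ell$ has the same effect on the two variables of the kernel, and $T_\ell^2-(\ell+1)$ is the sum over the vertices at distance $2$. Hence
\begin{equation}\label{wave}
(\ell+1)\,k_M(u_0,u_0';g_M)=\sum_{\substack{{\rm dist}(u,u_0)=1\\{\rm dist}(u',u_0')=1}}k_M(u,u';g_M)-\sum_{{\rm dist}(u,u_0)=2}k_M(u,u_0';g_M).
\end{equation}
Let $\Sigma_\ell\subset\mathcal V^2$ be the set of the $O(\ell^2)$ pairs on the right hand side. If subsets $\Sigma'_\ell\subseteq\Sigma_\ell$ meet each $\cG$-orbit in a bounded number of points, then
\begin{equation}\label{negligible}
\frac1{\ell+1}\sum_{\Sigma'_\ell}\kappa\to0\quad\text{as }\ell\to\infty.
\end{equation}
Indeed, a fixed finite set of orbits contributes $O(1/\ell)$, and by Cauchy--Schwarz the other orbits contribute at most a constant times the square root of a tail of (\ref{summable}).

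Let $\Gamma_\ell\subset G(\Q)$ be the stabilizer of the tree through $u_0$. It is discrete in $\PGL_2(\Q_\ell)$ and torsion-free. So it acts freely and without inversions on the tree, and it is a free group. We distinguish two cases.

\emph{First case: $\cG$ has no non-abelian free subgroup.} Suppose that $(\gamma,\gamma')\in\cG$ sends a given $(u,u')\in\Sigma_\ell$ into $\Sigma_\ell$. Then $\gamma$ lies in $\Gamma_\ell$ and moves $u$ by at most $4$. The intersection of $\Gamma_\ell$ with the first projection of $\cG$ is cyclic, so there are at most $9$ possibilities for $\gamma$, which determines $\gamma'$. Thus (\ref{negligible}) applies to $\Sigma_\ell$, and (\ref{wave}) gives $\kappa(u_0,u_0')=0$.

\emph{Second case: two elements $(\gamma_1,\gamma_1'),(\gamma_2,\gamma_2')\in\cG$ generate a non-abelian free group.} The limit $g$ of the $g_M$ satisfies $g\gamma_sg^{-1}=\gamma_s'$. These elements are not involutions, so they have unique lifts to $B^\times$ of trace $1$, and $g$ conjugates the lifts of the $\gamma_s$ to those of the $\gamma'_s$. As the lifts generate $B$, the Skolem--Noether theorem gives $g\in G(\Q)$. By (\ref{equivariance}) we can replace $(u'_0,g_M)$ by $(g^{-1}u_0',g^{-1}g_M)$ and assume $g=1$. Write $g_M=\exp(\xi_M/M)$ with $\xi_M/M\to0$. Then $\Ad(\gamma_s)\xi_M-\xi_M$ is bounded for $s=1,2$. The rotations $\gamma_1,\gamma_2$ have distinct axes, so $\xi_M$ is bounded, and we may assume $\xi_M\to\xi$. It follows that $\cG$ is the diagonal of $G(\Q)^2$.

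Write $u_0=x_0U$ and $u_0'=x_0g_fU$, where $g_f$ is trivial at almost all primes. For large $\ell$, the points $u_0$ and $u_0'$ have the same component at $\ell$. Let $\Sigma_\ell'$ be the set of pairs in $\Sigma_\ell$ whose components at $\ell$ are different. Suppose that $\gamma\in G(\Q)$ sends a pair of $\Sigma'_\ell$ to a pair of $\Sigma'_\ell$ occurring in the same sum of (\ref{wave}). Then $\gamma\in\Gamma_\ell$, and $\gamma$ fixes the vertex $u_{0,\ell}$, which is the midpoint of the pairs in the first sum and the second entry of those in the second sum. So $\gamma=1$, and (\ref{negligible}) applies to $\Sigma'_\ell$.

The $\ell+1$ remaining terms of (\ref{wave}) add up to $(T_\ell F_M)(x_0)$, where
$$F_M(z):=M^{-3}K_{a_M}(z,zg_Mg_f),\qquad z\in[G]/U',\quad U':=U\cap g_fUg_f^{-1}.$$
We have $F_M(z)=k_M(z_f,z_fg_f;z_\infty g_Mz_\infty^{-1})$. Since $k_M$ is $O(M)$-Lipschitz and $\xi_M$ is bounded, the $F_M$ are equicontinuous, and we may assume that they converge uniformly to a function $F$. We have shown that
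\begin{equation}\label{reduction}
\limsup_M\Big|k_M(u_0,u_0';g_M)-\frac{(T_\ell F)(x_0)}{\ell+1}\Big|\to0\quad\text{as }\ell\to\infty.
\end{equation}

Let $Q$ be a common multiple of the conductors of the one-dimensional automorphic representations of level $U'$. Average $T_\ell/(\ell+1)$ over a set of primes representing each class of $(\Z/Q\Z)^\times$ once. The resulting operator has norm at most $1$ on $C([G]/U')$ and kills the nontrivial one-dimensional representations. By Deligne's bound it tends to $0$ on each infinite-dimensional one as the primes grow. Its value on $F$ thus tends uniformly to $h_U^{-1}\int_{[G]}F$, and (\ref{reduction}) gives
$$\kappa(u_0,u_0')\leq\lim\Big|\int_{[G]}F_M\Big|.$$
Finally we have
$$\int_{[G]}F_M=M^{-3}\sum_\pi a_M(\pi)\dim\pi^U\cdot\frac{\theta_{m(\pi)}(g_M)}{2m(\pi)+1}\prod_\ell\frac{\overline{c_{\pi_\ell}(g_{f,\ell})}}{c_{\pi_\ell}(1)}.$$
The first fraction is $\sin(t|\xi|)/(t|\xi|)+o(1)$ uniformly, where $t=m(\pi)/M$ and $|\xi|$ is normalized as an angle of rotation. So $a_M(\pi)\dim\pi^U$ is multiplied by $b_M(\pi)+o(1)$, for a continuous function $b$ with $|b|\leq1$. The limit is $\int\overline a\,b\,d\mu$, which proves the proposition.
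\end{proof}

\subsection{Positivity of the local integral}

We finish the proof of Theorem \ref{product}.

Let $a_{i,M}$ be the characteristic function of the set $A_i(M)$ of (\ref{AiM}). We may assume that it has a local limit $\overline a_i$. Then $0\leq\overline a_i\leq1$, and $\overline a_i$ vanishes almost everywhere outside the closed set where the components at $v\in\cS_0\cup\{\infty\}$ lie in $\Omega_{v,i}$. Since $|A_i(M)|\gg M^2$ and $\dim\pi^U\gg M$ on $A_i(M)$, there is $\eta>0$ such that $\int\overline a_i\,d\mu\geq2\eta\,\mu(\Omega)$ for all $i$.

Choose $z>\eta^{-6}$, and let $\cS$ be the union of $\cS_0$, $\{\infty\}$ and the set of primes $\leq z$. Write $\Omega=\Omega_\cS\times\Omega^\cS$, and factor $\mu$ and $\nu$ accordingly. For a measurable $b:\Omega\to[0,1]$, let $b^\flat$ be the function on $\Omega_\cS$ obtained by integrating against the probability measure $\mu^\cS$. We set
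$$I^\flat(b_0,b_1,b_2):=\int_{\Omega_\cS^3}\max\big(0,\ b_0^\flat\otimes b_1^\flat\otimes b_2^\flat-z^{-1/2}\big)\,d\nu_\cS.$$

\begin{lemm}\label{lower}
If the $b_i:\Omega\to[0,1]$ are continuous, then $\int b_0\otimes b_1\otimes b_2\,d\nu\geq I^\flat(b_0,b_1,b_2)$.
\end{lemm}
\begin{proof}
For $d\geq1$ prime to $\cS$, let $v_d\geq d$ be the volume of $U^\cS\diag(d,1)U^\cS$, and let $f_d$ be $v_d^{-1/2}$ times its characteristic function. The $\widehat f_d$ form an orthonormal basis of $L^2(\mu^\cS)$. By (\ref{plancherel}) and density we have, for continuous $c_i:\Omega^\cS\to[0,1]$,
$$\int c_0\otimes c_1\otimes c_2\,d\nu^\cS=\sum_dv_d^{-1/2}\prod_i\langle c_i,\widehat f_d\rangle\geq\prod_i\int c_i\,d\mu^\cS-z^{-1/2},$$
since $d>z$ for $d\neq1$ and $\|c_i\|_2\leq1$. The left hand side is also nonnegative. We apply this to $c_i=b_i(\omega_i,\cdot)$ and integrate over $(\omega_0,\omega_1,\omega_2)\in\Omega_\cS^3$.
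\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Each set $\{\overline a_i^\flat\geq\eta\}$ has positive $\mu_\cS$-measure. By (\ref{positive}), the choice of the $\Omega_{\infty,i}$ and the positivity of $\mathcal I_\ell$ for $\ell\notin\cS_0$, the density of $\nu_\cS$ with respect to $\mu_\cS^{\otimes3}$ is positive almost everywhere on the product of these three sets. As $\eta^3>z^{-1/2}$, we get $I^\flat(\overline a_0,\overline a_1,\overline a_2)>0$.

Let $b_i:\Omega\to[0,1]$ be continuous. The sequence $a_{i,M}-b_{i,M}$ has local limit $\overline a_i-b_i$. By (\ref{holder}), Proposition \ref{sup} and Lemmas \ref{continuous} and \ref{lower}, we have
$$\liminf_MI(a_{0,M},a_{1,M},a_{2,M})\geq I^\flat(b_0,b_1,b_2)-O\Big(\sum_i\|\overline a_i-b_i\|_{L^1(\mu)}\Big),$$
where the implied constant only depends on $G$ and $U$. We now let $b_i$ tend to $\overline a_i$ in $L^1(\mu)$. Since $\nu_\cS$ is finite and absolutely continuous with respect to $\mu_\cS^{\otimes3}$, the right hand side tends to $I^\flat(\overline a_0,\overline a_1,\overline a_2)>0$. By (\ref{I}), the period is nonzero on some triple in $A_0(M)\times A_1(M)\times A_2(M)$, and such a triple is locally distinguished.
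\end{proof}

\end{document}
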